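\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=20mm]{geometry}
\setlist[enumerate,1]{label={\normalfont(\roman*)}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\bk}{\boldsymbol\kappa}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\title{\bf Uniform density of smooth steady Euler flows in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\bf Abstract:}
We determine the weak closure of the set of smooth solutions of the stationary Euler equations
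\[
u\cdot\nabla u+\nabla P=0,\qquad \dv u=0\qquad\text{in }\R^2 .
\]
Every Lipschitz function is a uniform limit of stream functions of $C^\infty$ steady flows with uniformly bounded velocities. Hence every bounded divergence-free field is a weak-$*$ limit of smooth, compactly supported steady flows. For a non-steady Lipschitz target of class $C^2$, the smallest error attainable with vorticity at most $M$ is exactly of order $1/M$. The proof builds thin steady walls of prescribed shape from multi-bump solutions of an elliptic equation with sublinear absorption. It rests on estimates that are uniform in the number of bumps.}

\section{Introduction and main results}

We study smooth solutions of the stationary Euler equations
\begin{equation}\label{euler}
u\cdot\nabla u+\nabla P=0,\qquad \dv u=0\qquad\text{in }\R^2 .
\end{equation}
In terms of the stream function, $u=\nabla^\perp\psi$, they are equivalent to
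\begin{equation}\label{stream}
\nabla^\perp\psi\cdot\nabla\Delta\psi=0 .
\end{equation}
We call $\psi\in C^\infty(\R^2)$ \emph{steady} if it satisfies \eqref{stream}. Radial functions are steady, and so are functions that locally solve an equation $\Delta\psi=f(\psi)$. Steady functions whose gradients have disjoint supports can be added.

Smooth steady flows obey many rigidity theorems. Hamel and Nadirashvili \cite{HN} proved that a bounded flow in the plane whose speed is bounded away from zero is a shear flow. Radial symmetry was proved by G\'omez-Serrano, Park, Shi and Yao \cite{GPSY} for compactly supported vorticity of one sign, and by Ruiz \cite{Ruiz} when $\{u\ne0\}$ is an annular domain. Flexibility results in the smooth class, such as \cite{CSv,CDG,EH}, deform a given steady state. Compactly supported flows that are not sums of radial ones were found only recently. Lipschitz examples appear in \cite{GPS,EFRS}. Enciso, Fern\'andez and Ruiz \cite{EFR} obtained $C^k$ examples by bifurcation from a radial flow, and Enciso and Fern\'andez \cite{EF} have now obtained $C^\infty$ examples.

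Weak solutions behave very differently. Choffrut and Sz\'ekelyhidi \cite{CSz} proved an $h$-principle for them by convex integration: every smooth steady flow on the torus is an $H^{-1}$ limit of $L^\infty$ weak solutions with prescribed larger energy density. These solutions are irregular, and smoothing them destroys the equation. In dimension three there are smooth steady flows that run through disjoint pipes in many directions \cite{DS}, but in the plane such pipes would cross. In fact, by the concentration-cancellation theorem of DiPerna and Majda \cite{DM}, a weak limit of planar steady flows is again a solution of \eqref{euler} if their energy and the total mass of their vorticity stay bounded.

This leaves the smooth counterpart of \cite{CSz}: \emph{which vector fields are weak limits of uniformly bounded smooth steady flows in the plane?} To our knowledge this has remained open, and it was not even known whether such a limit must solve \eqref{euler}. We show that incompressibility is the only constraint.

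\begin{theorem}\label{thm1}
There are absolute constants $C_0,C_1,\dots$ with the following property. For every $1$-Lipschitz function $\varphi:\R^2\to\R$ and every $\e>0$ there is a steady $\psi\in C^\infty(\R^2)$ such that
\[
\|\psi-\varphi\|_\infty\le C_0\e,\qquad \|D^k\psi\|_\infty\le C_k\e^{1-k}\quad(k\ge1).
\]
If $\varphi$ is constant on $B(x,2\e)$, then $\psi$ is constant near $x$, and if the first constant is zero then so is the second. In particular, $\psi$ has compact support whenever $\varphi$ does.
\end{theorem}

The bound for $k=1$ does not depend on $\e$. This gives the answer to the question above.

\begin{theorem}\label{thm2}
Let $\Omega$ be $\R^2$ or a smooth bounded planar domain, and let $v\in L^\infty(\Omega;\R^2)$ be divergence-free and tangent to $\partial\Omega$. Then there are solutions $u_n\in C_c^\infty(\Omega;\R^2)$ of \eqref{euler} with
\[
\|u_n\|_\infty\le C_1\|v\|_\infty,\qquad u_n\overset{*}{\rightharpoonup}v\quad\text{in }L^\infty(\Omega).
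\]
\end{theorem}

The growth of the vorticity in Theorem \ref{thm1} is optimal.

\begin{theorem}\label{thm3}
Let $\varphi\in C^2(\R^2)$ be Lipschitz, and assume that $\nabla^\perp\varphi$ is not a solution of \eqref{euler}. Then there are $c_\varphi,C_\varphi>0$ such that, for all $M\ge1$,
\[
\frac{c_\varphi}{M}\le\inf\big\{\|\psi-\varphi\|_\infty \;\big|\; \psi\text{ steady},\ \|\Delta\psi\|_\infty\le M\big\}\le\frac{C_\varphi}{M}.
\]
\end{theorem}

The approximating flows are made of thin walls, across which the stream function jumps from one constant to another. The following statement is the heart of the paper.

\begin{theorem}\label{thm4}
There are absolute constants $A_0,A_1,\dots$ such that, for every finite or infinite union $D$ of closed squares of the grid $\Z^2$, there is a steady function $\Psi_D$ with
\[
\Psi_D=\one_D\ \text{ on }\{x\mid\dist(x,\partial D)\ge\tfrac1{10}\},\qquad \|D^k\Psi_D\|_\infty\le A_k\quad(k\ge0).
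\]
\end{theorem}

Already for a long rectangle $D$, the function $\Psi_D$ has non-circular closed streamlines, so the planar existence results of \cite{EFR,EF} follow. Unlike \cite{CSz}, we do not prescribe the energy density. Our flows are at rest between the walls, and our constants are very large.

The method comes from the work of C.~Zhang and X.~Zhang \cite{ZZ} on multi-bump solutions of $-\Delta v-K(x)v+v^{q-1}=0$, $1<q<2$. Following Cerami, Passaseo and Solimini \cite{CPS}, they split a function into a submerged part and one emerging part for each bump. They fix the barycenter of each emerging part at the price of a Lagrange multiplier. The sublinear absorption makes the supports compact. Its linearization is singular but has a favorable sign, and this leads to stability estimates in region-wise maximum norms that do not depend on the number of bumps. We use the same scheme. A wall in Theorem \ref{thm1} contains a number of bumps that grows without bound as $\e\to0$, so this uniformity is what keeps the velocity bounded.

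Two new difficulties arise. First, the solution must take different constant values on the two sides of the wall. We therefore use two absorption terms, which agree on the ridge of the wall and produce the same pressure on both sides. Nonlinearities that are only locally autonomous were used for \eqref{euler} in \cite{EFR,EH}.

Second, in \cite{CPS,ZZ} the multipliers are removed by maximizing over the positions of the bumps. Here the positions are dictated by $\partial D$, and there is no potential to hold the bumps in place. We put positive bumps at the vertices of a triangulated truss along $\partial D$, and a weak negative bump near the middle of each edge. The strength of the negative bump controls the tension in that edge. The residual forces on the vertices are small, but they could accumulate along a long wall. We show that they do not, by proving
\[
\Big|W(\ba)-\sum_b\tau_b\,s_b(\ba)\Big|\le e^{-4\ell/3}\sum_b|s_b(\ba)| .
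\]
Here $\ba$ is any displacement of the vertices, $W(\ba)$ is the work of the forces, $s_b(\ba)$ is the elongation of the edge $b$, $\tau_b$ is an explicit tension, and $\ell$ is the edge length. By duality, all residual forces can be absorbed by small changes of the tensions. The compact support of the stress is essential for this inequality. Balanced networks of bumps of both signs were used in \cite{MPW,AMPW} for Schr\"odinger equations, and our treatment of a single bump is a version of the classical desingularization of point vortices \cite{SVS,CLW}.

The paper is organized as follows. Section 2 introduces the absorption terms, the profile of a bump and the truss. Section 3 proves the stability estimates for the emerging and submerged parts. Section 4 estimates the forces between the bumps. Section 5 removes the multipliers and proves Theorem \ref{thm4} for bounded $D$. Section 6 passes to infinitely many bumps and completes the proofs of all four theorems.

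\begin{notation}
\normalfont We write $x^\perp=(-x_2,x_1)$ and $B_r=B(0,r)$, and we identify radial functions with functions of $r=|x|$. A \emph{rigid field} is a vector field $R(x)=z+\theta x^\perp$ with $z\in\R^2$ and $\theta\in\R$. The symmetric part of $\nabla\xi$ is $\nabla^s\xi$; it vanishes for rigid fields. Unless stated otherwise, $C$, $c$ and the constants in $O(\cdot)$ are absolute. In particular, they do not depend on $D$ or on the parameter $\ell$ introduced below. We always assume that $\ell$ exceeds an absolute constant. Standard elliptic estimates are used as in \cite{GT}.
\end{notation}

\section{Preliminary results}

This section fixes the ingredients of the construction. Let $G=-\frac1{2\pi}\log|x|$, and let $K$ be the decaying fundamental solution of $-\Delta+1$. We recall that $K>0$, that $K,\nabla K\in L^1(\R^2)$, that $\nabla(K-G)$ is bounded near the origin, and that
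\begin{equation}\label{K}
K^{(j)}(r)=(-1)^j(8\pi r)^{-1/2}e^{-r}\big(1+O(r^{-1})\big)\quad\text{as }r\to\infty,\qquad 0\le j\le3 .
\end{equation}

We begin with the absorption terms. Put $c_0=0$ and $c_1=\frac14$. For $\sigma\in\{0,1\}$ fix a continuous, strictly increasing function $f_\sigma:\R\to\R$, smooth on $(c_\sigma,\infty)$, such that
\begin{gather*}
f_\sigma(t)=t\ \text{ for }t\ge1,\qquad f_\sigma(t)=t-c_\sigma\ \text{ for }t\le c_\sigma,\\
f_\sigma(c_\sigma+s)=s(\log s)^4\ \text{ for small }s>0,\qquad \int_{c_\sigma}^1f_\sigma=\frac12 .
\end{gather*}
The last condition can be met, since it asks for the mean value $\frac12$ or $\frac23$ of a function that increases from $0$ to $1$. With $V_\sigma(t)=\int_{c_\sigma}^tf_\sigma$ it gives
\begin{equation}\label{match}
V_\sigma(c_\sigma)=0,\qquad V_\sigma(t)=t^2/2\quad\text{for }t\ge1 .
\end{equation}
Part (i) of the next lemma is an instance of the classical compact support principle; see \cite{PSZ}.

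\begin{lemma}\label{dead}
Let $M\ge1$, and let $v\in C^2(B(x_0,r))$ satisfy $\Delta v=f_\sigma(v)$ and $c_\sigma\le v\le M$.
\begin{enumerate}
\item There is $r_M$, depending only on $M$, such that $v(x_0)=c_\sigma$ if $r>r_M$.
\item The function $v$ is smooth, and $|D^kv(x_0)|\le C(k,M,r)$ for every $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $x_0=0$. Replace $v$ by $v-c_\sigma$, and put $f=f_\sigma(c_\sigma+\cdot)$ and $V=V_\sigma(c_\sigma+\cdot)$.

(i) The function $V^{-1/2}$ is integrable at $0^+$ and not at $+\infty$. Hence the relation $|s|=\int_0^{\beta(s)}V^{-1/2}$ defines an even function $\beta\in C^2(\R)$ with $\beta(0)=0$, $\beta''=\frac12f(\beta)$ and $\beta(s)\to\infty$ as $s\to\infty$. Since $f$ is increasing, $\bar v=\beta(x_1)+\beta(x_2)$ satisfies $\Delta\bar v\le f(\bar v)$. Choose $r_M$ with $\beta(r_M/\sqrt2)\ge M$. Then $v\le\bar v$ on $\partial B_{r_M}$, hence in $B_{r_M}$ by comparison. So $v(0)=0$.

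(ii) Here constants depend on $M$ and $r$. Let $x\in B_{r/2}$ with $t:=v(x)>0$, and put $\Lambda=(1+|\log t|)^4$. Considering $s\le t$ and $s\ge t$ separately, we see that $f(s)\le C\Lambda(s+t)$ for $0\le s\le M$. Set $\varrho=\frac r2\Lambda^{-1/2}$ and $\tilde v(y)=v(x+\varrho y)/t$. In $B_1$,
\[
\Delta\tilde v=\tilde f(\tilde v):=\varrho^2t^{-1}f(t\tilde v),\qquad 0\le\tilde f(\tilde v)\le C(\tilde v+1),\qquad \tilde v(0)=1 .
\]
Harnack's inequality for $\tilde v+1$ bounds $\tilde v$ in $B_{1/2}$. The gradient estimate then gives $\frac12\le\tilde v\le2$ in a ball $B_c$. Since $|f^{(j)}(s)|\le C_js^{1-j}(1+|\log s|)^4$ on $(0,2M]$, the function $\tilde f$ is bounded in every $C^j([\frac12,2])$, uniformly in $t$. Schauder estimates yield
\begin{equation}\label{flat}
|D^kv(x)|\le C_k\,t\varrho^{-k}\le C_k'\,v(x)^{3/4}\qquad\text{in }B_{r/2}\cap\{v>0\}.
\end{equation}
In particular $\sqrt v$ is Lipschitz in $B_{r/2}$. If $v(x')=0$, the right-hand side of \eqref{flat} is therefore $O(|x-x'|^{3/2})$. By induction on $k$, all derivatives of $v$ exist in $B_{r/2}$, are continuous, and vanish on $\{v=0\}$. The same argument applies around any other point of $B_r$.
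\end{proof}

Next we choose the profile of a bump. Fix a smooth, radial, nonincreasing function $\rho_0$ that is supported in $\overline{B_1}$, is constant on $B_{4/5}$, and has integral $1$. Let $v_0=G*\rho_0$. Then $v_0=G$ outside $B_1$, and
\[
w(r):=-v_0'(r)=\frac1r\int_0^r\rho_0(s)s\,ds>0\qquad(r>0).
\]
Define $g$ by $g(v_0(r))=\rho_0(r)$, and by $g(t)=\rho_0(0)$ for $t\ge v_0(0)$. The function $g$ is smooth and nondecreasing. It vanishes on $(-\infty,0]$ and is constant on $[v_0(\frac45),\infty)$, and $-\Delta v_0=g(v_0)$.

\begin{lemma}\label{nondeg}
Every bounded solution of $-\Delta\zeta=g'(v_0)\zeta$ in $\R^2$ has the form $z\cdot\nabla v_0$ with $z\in\R^2$.
\end{lemma}

\begin{proof}
Let $\zeta_m(r)$ be the coefficient of $\cos m\vartheta$ or $\sin m\vartheta$ in the Fourier series of $\zeta$. The potential $Q=g'(v_0)=|\rho_0'|/w$ is supported in $[\frac45,1]$. Hence $\zeta_m$ is a multiple of $r^m$ for $r\le\frac45$ and of $r^{-m}$ for $r\ge1$.

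Let $m\ge1$. Since $w$ solves the equation for $m=1$, we have $(rw^2(\zeta_m/w)')'=(m^2-1)w\zeta_m/r$. Multiply by $\zeta_m/w$ and integrate. The boundary terms vanish, and we get
\[
\int_0^\infty\Big(w^2\big|(\zeta_m/w)'\big|^2+\frac{m^2-1}{r^2}\zeta_m^2\Big)r\,dr=0 .
\]
Thus $\zeta_m=0$ for $m\ge2$, and $\zeta_1$ is a multiple of $w$.

Let $m=0$ and suppose $\zeta_0\not\equiv0$. We may assume that $\zeta_0=1$ on $[0,\frac45]$. For $r\ge\frac45$ we have $rw\ge\frac8{25}\rho_0(0)$, so $\int_0^1Qr\,dr\le\frac{25}8$. As long as $\zeta_0$ is positive, it is nonincreasing and $-r\zeta_0'\le\frac{25}8$. Therefore $\zeta_0\ge1-\frac{25}8\log\frac54>0$ on $[0,1]$. It follows that $\zeta_0'(1)=-\int_0^1Q\zeta_0r\,dr<0$. This is impossible, because $\zeta_0$ is constant for $r\ge1$.
\end{proof}

Finally we describe the truss. Let $\ell$ be large, and put
\[
\eta=e^{-2\ell},\qquad L=100\ell .
\]
Until the end of Section 5, $D$ is a nonempty finite union of closed squares of the grid $L\Z^2$, and $\Gamma=\partial D$. Tile the plane by closed equilateral triangles of side $\ell$. Let $\mathcal T$ be the set of triangles that meet $\Gamma$, and let $X$ be the set of their vertices. Let $E$ be the set of \emph{all} edges of the tiling with both endpoints in $X$. An edge $b\in E$ has endpoints $x_b^\pm$, midpoint $m_b$ and direction $t_b=(x_b^+-x_b^-)/\ell$.

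The bumps are indexed by $I=X\sqcup E$. Their \emph{sites} are $\bar p_x=x$ for $x\in X$ and $\bar p_b=m_b$ for $b\in E$. We shall use the following facts.
\begin{enumerate}[label=(T\arabic*)]
\item Distinct sites are at distance at least $\ell/2$. Hence a ball of radius $O(\ell)$ contains $O(1)$ sites.
\item Distinct vertices that are not joined by an edge of $E$ are at distance at least $\sqrt3\,\ell$.
\item A vertex that is not an endpoint of $b$ is at distance at least $\sqrt3\,\ell/2$ from $m_b$.
\end{enumerate}
Write $d(x)=\dist(x,X)$, and define
\[
N=\{d<\ell\},\qquad U_1=D\setminus\overline N,\qquad U_0=\R^2\setminus(D\cup\overline N).
\]
Since $\Gamma\subset N$, the sets $U_0$ and $U_1$ are open, and $\partial U_\sigma\subset\partial N$. We set
\[
\big(f(x,t),V(x,t)\big)=
\begin{cases}
(t,\ t^2/2),&x\in\overline N,\\
\big(\eta f_\sigma(t/\eta),\ \eta^2V_\sigma(t/\eta)\big),&x\in U_\sigma .
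\end{cases}
\]
Then $f=\partial_tV$ is strictly increasing in $t$, and $|f(x,t)-t|\le C\eta$ for all $x$ and $t$. By \eqref{match}, $f(x,t)=t$ and $V(x,t)=t^2/2$ for all $x$ when $t\ge\eta$.

\section{Local stability estimates}

In this section we solve two auxiliary problems. The first gives the emerging part of one bump, with fixed barycenter, in a small external field. The second gives the submerged part generated by all the bumps. No estimate depends on the number of bumps.

For $\Lambda>0$, let $\mathcal P_\Lambda$ be the set of $\Lambda$-Lipschitz functions on $\R^2$ that are supported in $\overline{B_{3/2}}$ and have integral $1$. It is convex, and it is compact in the uniform norm.

\begin{proposition}\label{core}
There are $\e_0,\Lambda>0$ and a continuous map $h\mapsto(v,\mu,\lambda)$, from the closed ball of radius $\e_0$ in $C^1(\overline{B_2})$ to $C^1(\overline{B_2})\times\R\times\R^2$, with the following properties. The function
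\[
\rho[h]:=g(v)+(\lambda\cdot y)\,g'(v),
\]
extended by zero, belongs to $\mathcal P_\Lambda$, and
\begin{equation}\label{coreeq}
v=G*\rho[h]+h-\mu\quad\text{in }B_2,\qquad \int_{B_2}y\,g(v)=0,\qquad\int_{B_2}g(v)>0 .
\end{equation}
Moreover, for every rigid field $R$,
\begin{equation}\label{mult}
\int_{B_2}\rho[h]\,R\cdot\nabla v=-\lambda\cdot R(0)\int_{B_2}g(v).
\end{equation}
\end{proposition}

\begin{proof}
On $C^1(\overline{B_2})\times\R\times\R^2$ consider the $C^1$ map
\[
\mathcal G(v,\mu,\lambda)=\Big(v-G*\rho+\mu,\ \int\rho-1,\ \int_{B_2}y\,g(v)\Big),\qquad\rho=\big(g(v)+(\lambda\cdot y)g'(v)\big)\one_{B_2}.
\]
It vanishes at $(v_0,0,0)$, and its derivative there is a compact perturbation of the identity. Let $(\zeta,\dot\mu,\dot\lambda)$ lie in the kernel, and put $\dot\rho=g'(v_0)(\zeta+\dot\lambda\cdot y)$. Then
\[
\zeta=G*\dot\rho-\dot\mu,\qquad\int\dot\rho=0,\qquad\int y\,g'(v_0)\zeta=0 .
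\]
The first two relations extend $\zeta$ to a bounded function on $\R^2$. Since $\nabla v_0=G*\nabla\rho_0$ and $\nabla\rho_0=g'(v_0)\nabla v_0$, we have
\[
\int\dot\rho\,\nabla v_0=\int(G*\dot\rho)\nabla\rho_0=\int\zeta\,g'(v_0)\nabla v_0 .
\]
Hence $0=\int(\dot\lambda\cdot y)\nabla\rho_0=-\dot\lambda$. By Lemma \ref{nondeg}, $\zeta=z\cdot\nabla v_0$. The third relation now reads $0=\int y\,(z\cdot\nabla\rho_0)=-z$. So $\zeta=0$ and $\dot\mu=0$, and the derivative is invertible.

The inverse function theorem solves $\mathcal G(v,\mu,\lambda)=(h,0,0)$ for small $h$, with
\[
\|v-v_0\|_{C^1}+|\mu|+|\lambda|\le C\|h\|_{C^1}.
\]
If $\e_0$ is small, then $v<0$ for $\frac32\le|y|\le2$ and $\int g(v)>0$. Also $\rho[h]$ is uniformly Lipschitz. Finally, $\dv R=0$, so $\int g(v)R\cdot\nabla v=0$ and
\[
\int(\lambda\cdot y)\,R\cdot\nabla\big(g(v)\big)=-\int g(v)\,\lambda\cdot R(y).
\]
Since $R$ is affine, the barycenter condition in \eqref{coreeq} gives \eqref{mult}.
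\end{proof}

A \emph{configuration} is a tuple $\bk=\big((\rho_i)_{i\in I},(p_b,q_b)_{b\in E}\big)$ such that
\begin{equation}\label{conf}
\rho_i\in\mathcal P_\Lambda,\qquad|p_b-m_b|\le\ell^{-2},\qquad-e^{-\ell/2}\le q_b\le-\tfrac12e^{-\ell/2}.
\end{equation}
The configurations form a nonempty compact convex set $\mathcal K$. For $x\in X$ we put $p_x=x$ and $q_x=1$. Define
\[
\omega_i(x)=q_i\eta^{-2}\rho_i\Big(\frac{x-p_i}\eta\Big),\qquad\omega=\sum_{i\in I}\omega_i .
\]

Let $\tilde K=\chi K$, where $\chi$ is a radial cut-off function with bounded derivatives, equal to $1$ for $r\le3\ell$ and to $0$ for $r\ge3\ell+1$. Then $(-\Delta+1)\tilde K=\delta_0+k$, where $k$ is smooth and $|k|\le Ce^{-3\ell}$. Put
\[
\phi_i=\tilde K*\omega_i,\qquad k_i=k*\omega_i,\qquad\phi=\sum_{i\in I}\phi_i .
\]
The functions $\phi_i$ and $k_i$ are supported in $B(\bar p_i,3\ell+2)$, and
\begin{equation}\label{phi1}
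(-\Delta+1)\phi_i=\omega_i+k_i,\qquad|k_i|\le Ce^{-3\ell},\qquad\|\nabla\phi_i\|_{1}\le C .
\end{equation}
For $|x-p_i|\ge1$ and $j=0,1$ we have
\begin{equation}\label{phi2}
D^j\phi_i(x)=q_iD^j\tilde K(x-p_i)+O(\eta),\qquad|D^j\tilde K(x-p_i)|\le Ce^{-|x-p_i|}.
\end{equation}
By (T1), only $O(1)$ of the $\phi_i$ and $k_i$ are nonzero at any point.

\begin{proposition}\label{sub}
For every $\bk\in\mathcal K$, the equation
\begin{equation}\label{main}
-\Delta\psi+f(x,\psi)=\omega\qquad\text{in }\R^2
\end{equation}
has a unique solution $\psi\in C^2_c(\R^2)$. It depends continuously on $\bk$ in the $C^1$ norm, and:
\begin{enumerate}
\item $\|\psi-\phi\|_{C^1(\R^2)}\le C\eta$;
\item $\psi>\eta$ at all points within distance $c\eta$ of $\partial N$;
\item $\psi\ge c_\sigma\eta$ in $U_\sigma$, with equality at all points where $d\ge4\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1.} We have $V\ge0$ and $V(x,t)\ge ct^2-C\one_D(x)$, and $V(x,0)=0$ outside $D$. Hence the convex functional $\int\frac12|\nabla\psi|^2+V(x,\psi)-\omega\psi$ is coercive and lower semicontinuous on $H^1(\R^2)$, and it is finite at $0$. Its minimizer $\psi$ solves \eqref{main} in the sense of distributions. By \eqref{phi1},
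\[
(-\Delta+1)(\psi-\phi)=\psi-f(x,\psi)-\sum_ik_i=O(\eta).
\]
So $\psi-\phi$ is the convolution of $K$ with a function that is $O(\eta)$. This proves (i). In particular $\psi\in H^1$ is Lipschitz, so $\psi\to0$ at infinity.

\textbf{Step 2.} Let $x\in\partial N$, so that $d(x)=\ell$. The parallelogram law gives $|x-m_b|^2\ge\ell^2-\ell^2/4$ for every $b\in E$. By \eqref{K}, \eqref{conf}, \eqref{phi2} and (i),
\[
\psi(x)\ge K(\ell)-Ce^{-(1+\sqrt3)\ell/2}-C\eta\ge2\eta .
\]
Since $|\nabla\psi|\le C$ within distance $1$ of $\partial N$, we obtain (ii). Thus $f(x,\psi)=\psi$ near $\partial N$. The function $f(x,\psi(x))$ is therefore locally H\"older continuous on $\R^2$, and $\psi\in C^2$.

\textbf{Step 3.} Suppose that $\psi<c_\sigma\eta$ somewhere in $U_\sigma$. By (ii) and the decay of $\psi$, it then has an interior minimum below $c_\sigma\eta$. At this point $0\le\Delta\psi=\eta f_\sigma(\psi/\eta)<0$, which is absurd.

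If $d(x)\ge3\ell$, then $|x-p_i|\ge2\ell$ for all $i$, so $\psi(x)\le M\eta$ with an absolute constant $M$. If $d(x_0)\ge4\ell$, the ball $B(x_0,\ell)$ lies in $\{d>3\ell\}$ and in one of the sets $U_\sigma$. Lemma \ref{dead}(i), applied to $\psi/\eta$, gives $\psi(x_0)=c_\sigma\eta$. This proves (iii), and shows that $\psi$ is supported in a compact set independent of $\bk$.

\textbf{Step 4.} Uniqueness follows by testing the equation for a difference of two solutions with that difference, because $f$ is increasing in $t$. For fixed $D$ and $\ell$, the solutions are bounded in $W^{2,3}$, hence precompact in $C^1$. Together with uniqueness, this gives the continuity.
\end{proof}

The field that acts on the $i$-th bump is
\begin{equation}\label{hi}
h_i(y)=q_i^{-1}\psi(p_i+\eta y)-(G*\rho_i)(y)-\gamma_i,\qquad y\in\overline{B_2},
\end{equation}
where the constant $\gamma_i$ is chosen so that $h_i(0)=0$.

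\begin{corollary}\label{hsmall}
The map $\bk\mapsto h_i\in C^1(\overline{B_2})$ is continuous, and $\max_{i\in I}\|h_i\|_{C^1}\le Ce^{-3\ell/2}\le\e_0$.
\end{corollary}

\begin{proof}
Continuity follows from Proposition \ref{sub}. We have
\[
\nabla h_i(y)=\frac\eta{q_i}\nabla(\psi-\phi_i)(p_i+\eta y)+\eta\int\nabla(K-G)\big(\eta(y-y')\big)\rho_i(y')\,dy' .
\]
By Proposition \ref{sub}(i) and \eqref{phi2}, $|\nabla(\psi-\phi_i)|\le C$ on $B(p_i,2\eta)$. Also $|q_i|^{-1}\le2e^{\ell/2}$.
\end{proof}

\section{Forces between any finite number of bumps}

For $\bk\in\mathcal K$ we define the \emph{force} on the $i$-th bump by
\[
F_i=\int\omega_i\nabla\psi .
\]
In Section 5 it will turn out to be a multiple of the Lagrange multiplier. Here we compute the forces on the negative bumps. We also represent the forces on the vertices by tensions in the edges, with an error that is uniformly small on each edge.

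\subsection{Preliminary}

For a displacement $\ba=(a_x)_{x\in X}\in(\R^2)^X$ and an edge $b\in E$, define the elongation and the rotation
\[
s_b=s_b(\ba)=t_b\cdot(a_{x_b^+}-a_{x_b^-}),\qquad\theta_b=\ell^{-1}t_b^\perp\cdot(a_{x_b^+}-a_{x_b^-}).
\]
For every $x\in X$ fix an edge $b(x)\in E$ with endpoint $x$. To each bump we attach a rigid field:
\begin{equation}\label{Ri}
R_b(y)=a_{x_b^-}+\theta_b(y-x_b^-)^\perp,\qquad R_x(y)=a_x+\theta_{b(x)}(y-x)^\perp .
\end{equation}
These fields are linear in $\ba$. If $\ba$ is the restriction of a rigid field $R$, they all equal $R$. Note that
\begin{equation}\label{ends}
R_b(x_b^-)=a_{x_b^-},\qquad R_b(x_b^+)=a_{x_b^+}-s_bt_b .
\end{equation}
Let $S_i$ be the sum of $|s_b|$ over the edges with $|m_b-\bar p_i|\le30\ell$. By (T1),
\begin{equation}\label{S}
\sum_{i\in I}S_i\le C\sum_{b\in E}|s_b| .
\end{equation}
The following lemma is a discrete inequality of Korn type.

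\begin{lemma}\label{korn}
For every $\ba$ there is $\xi\in C_c^\infty(\R^2;\R^2)$ such that, for all $i\in I$,
\[
\xi=R_i\ \text{ on }B(\bar p_i,\ell/8),\qquad|\xi-R_i|+\ell|\nabla(\xi-R_i)|\le CS_i\ \text{ on }B(\bar p_i,4\ell).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Fix $i$. We find a rigid field $R$ such that
\begin{equation}\label{locrig}
|a_x-R(x)|\le CS_i\qquad\text{for all }x\in X\cap B(\bar p_i,13\ell).
\end{equation}
A displacement of the vertices of one triangle is rigid if its three elongations vanish. By linear algebra and scaling, every $\triangle\in\mathcal T$ therefore carries a rigid field $R_\triangle$ with $|a_x-R_\triangle(x)|\le C\sum_{b\subset\triangle}|s_b|$ at its vertices.

Choose $y_0\in\Gamma$ with $|y_0-\bar p_i|\le3\ell/2$ and a triangle $\triangle_0\ni y_0$, and put $R=R_{\triangle_0}$. A point $x$ as in \eqref{locrig} is a vertex of a triangle that contains some $y\in\Gamma$, and $|y-y_0|<16\ell<L$. Disjoint closed edges of the grid $L\Z^2$ are at distance at least $L$. So $y$ and $y_0$ lie on one grid edge of $\Gamma$, or on two that meet. They are thus joined in $\Gamma$ by a path of length less than $16\sqrt2\,\ell$.

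The triangles that meet this path belong to $\mathcal T$ and lie in $B(\bar p_i,26\ell)$, so there are $O(1)$ of them. The path is connected, and the triangles containing any given point are connected through common edges. Hence any two of our triangles are joined by a chain of them in which neighbors share an edge. The rigid fields of two neighbors differ by $O(S_i)$ at two points at distance $\ell$, hence on all of $B(\bar p_i,26\ell)$. Summing along the chain gives \eqref{locrig}.

\textbf{Step 2.} Apply \eqref{Ri} to the displacement $\ba-R|_X$ and use \eqref{locrig}. For $|\bar p_j-\bar p_i|\le10\ell$ we get
\begin{equation}\label{RjR}
|R_j-R|+\ell|\nabla(R_j-R)|\le CS_i\qquad\text{on }B(\bar p_i,4\ell).
\end{equation}
Intersect the Voronoi cell of the site $\bar p_j$ with $B(\bar p_j,5\ell)$, and let $\chi_j$ be the mollification at scale $\ell/8$ of the indicator function of this set. Then $\chi_j\ge0$, $\sum_j\chi_j\le1$, $|\nabla\chi_j|\le C/\ell$, and $\chi_j$ is supported in $B(\bar p_j,6\ell)$. Moreover, $\chi_j=1$ on $B(\bar p_j,\ell/8)$ by (T1), and $\sum_j\chi_j=1$ on every ball $B(\bar p_i,4\ell)$. Put $\xi=\sum_j\chi_jR_j$. On $B(\bar p_i,4\ell)$ we have $\xi-R_i=\sum_j\chi_j(R_j-R_i)$, and \eqref{RjR} completes the proof.
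\end{proof}

\subsection{Local resolution of the forces}

For $b\in E$ put
\[
\Phi_b(p)=K(p-x_b^+)+K(p-x_b^-),\qquad\tau_b=K'(\ell)+q_b\,t_b\cdot\nabla K(x_b^+-p_b).
\]

\begin{lemma}\label{midforce}
For all $\bk\in\mathcal K$ and $b\in E$, we have $F_b/q_b=\nabla\Phi_b(p_b)+O(e^{-5\ell/6})$.
\end{lemma}

\begin{proof}
Since $\nabla\tilde K$ is odd, $\int\omega_b\nabla\phi_b=0$. Proposition \ref{sub}(i) and \eqref{phi2} then give
\[
F_b/q_b=\sum_{j\ne b}q_j\nabla\tilde K(p_b-p_j)+O(\eta).
\]
The endpoints of $b$ contribute $\nabla\Phi_b(p_b)$. The other vertices contribute $O(e^{-\sqrt3\ell/2})$ by (T3). The other edges contribute $O(e^{-\ell})$ by (T1) and \eqref{conf}.
\end{proof}

The work of the forces along a displacement $\ba$ is the linear functional
\[
W(\ba)=\sum_{i\in I}\int\omega_i\,R_i\cdot\nabla\psi .
\]

\begin{proposition}\label{work}
For all $\bk\in\mathcal K$ and all $\ba$,
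\[
\Big|W(\ba)-\sum_{b\in E}\tau_bs_b(\ba)\Big|\le e^{-4\ell/3}\sum_{b\in E}|s_b(\ba)| .
\]
\end{proposition}

\begin{proof}
Let $\xi$ be given by Lemma \ref{korn}. Then $W(\ba)=\int\omega\,\xi\cdot\nabla\psi$.

\textbf{Step 1.} Consider the stress tensor
\[
T=\nabla\psi\otimes\nabla\psi-\Big(\frac12|\nabla\psi|^2+V(x,\psi)\Big)\mathrm{Id}.
\]
By Proposition \ref{sub}(ii), $V(x,\psi)=\psi^2/2$ near $\partial N$. Hence $T\in C^1(\R^2)$, and $\dv T=-\omega\nabla\psi$ by \eqref{main}. Therefore
\[
W(\ba)=\int T:\nabla^s\xi .
\]
By Proposition \ref{sub}(iii) and \eqref{match}, $T$ vanishes on $\{d\ge4\ell\}$, \emph{on both sides of the wall}. Define the symmetric bilinear form
\[
T_0(\alpha,\beta)=\frac12\big(\nabla\alpha\otimes\nabla\beta+\nabla\beta\otimes\nabla\alpha\big)-\frac12\big(\nabla\alpha\cdot\nabla\beta+\alpha\beta\big)\mathrm{Id},
\]
which satisfies
\begin{equation}\label{divT0}
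\dv T_0(\alpha,\beta)=\tfrac12(\Delta\alpha-\alpha)\nabla\beta+\tfrac12(\Delta\beta-\beta)\nabla\alpha .
\end{equation}
Both $T$ and $T_0(\phi,\phi)$ vanish outside $\bigcup_iB(\bar p_i,4\ell)$. On $B(\bar p_i,4\ell)$ we have $|\nabla^s\xi|\le CS_i/\ell$, and $\nabla^s\xi=0$ on the balls $B(\bar p_i,\ell/8)$. Outside these small balls, $|\phi|+|\nabla\phi|\le C$. Also $|V(x,\psi)-\psi^2/2|\le C\eta^2$ everywhere, by \eqref{match} and Proposition \ref{sub}(iii). So Proposition \ref{sub}(i) gives $|T-T_0(\phi,\phi)|\le C\eta$ outside the small balls. Thus
\begin{equation}\label{W1}
W(\ba)=\sum_{i,j\in I}J_{ij}+O\Big(\ell\eta\sum_iS_i\Big),\qquad J_{ij}:=\int T_0(\phi_i,\phi_j):\nabla^s\xi .
\end{equation}
For each $i$, only $O(1)$ of the $J_{ij}$ are nonzero.

\textbf{Step 2.} In $J_{ij}$ we may replace $\xi$ by $\zeta_i=\xi-R_i$. By \eqref{divT0} and \eqref{phi1},
\[
J_{ij}=\frac12\int(\omega_i+k_i)\,\zeta_i\cdot\nabla\phi_j+\frac12\int(\omega_j+k_j)\,\zeta_i\cdot\nabla\phi_i .
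\]
Both integrands are supported in $B(\bar p_i,3\ell+2)$, and $|\zeta_i|+\ell|\nabla\zeta_i|\le CS_i$ on $B(\bar p_i,4\ell)$. Moreover, $\omega_i\zeta_i=0$. The terms containing $k_i$ or $k_j$ are $O(e^{-3\ell}S_i)$ by \eqref{phi1}. Hence $J_{ii}=O(\eta S_i)$, and for $j\ne i$ we obtain from \eqref{phi2} that
\begin{equation}\label{Jij}
J_{ij}=\tfrac12q_iq_j\,\zeta_i(p_j)\cdot\nabla\tilde K(p_j-p_i)+O(\eta S_i).
\end{equation}

\textbf{Step 3.} Call a pair $i\neq j$ \emph{bonded} if $\{i,j\}\subset\{x_b^-,x_b^+,b\}$ for some $b\in E$; this edge is then unique. If the pair is not bonded, (T1)--(T3) and \eqref{conf} bound $|q_iq_j|e^{-|p_i-p_j|}$ by
\[
Ce^{-\sqrt3\ell},\qquad Ce^{-(1+\sqrt3)\ell/2},\qquad Ce^{-3\ell/2},
\]
according as it consists of two vertices, a vertex and an edge, or two edges. In all three cases $J_{ij}=O(e^{-(1+\sqrt3)\ell/2}S_i)$.

Now consider the six ordered bonded pairs of an edge $b$. For these, $\tilde K=K$ in \eqref{Jij}. The vector $\nabla K(p_j-p_i)$ is parallel to $p_j-p_i$, so it is orthogonal to $R(p_j)-R(p_i)$ for every rigid field $R$. Using this for $R_i$ and $R_b$, together with $\xi(p_i)=R_i(p_i)$, we get
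\[
\zeta_i(p_j)\cdot\nabla K(p_j-p_i)=\big((\xi-R_b)(p_j)-(\xi-R_b)(p_i)\big)\cdot\nabla K(p_j-p_i).
\]
By \eqref{ends}, the field $\xi-R_b$ vanishes at $x_b^-$ and at $p_b$, and equals $s_bt_b$ at $x_b^+$. The six main terms in \eqref{Jij} therefore add up to
\[
s_b\,t_b\cdot\big(\nabla K(x_b^+-x_b^-)+q_b\nabla K(x_b^+-p_b)\big)=\tau_bs_b .
\]
By \eqref{W1} and \eqref{S}, the total error is at most $C(\ell\eta+e^{-(1+\sqrt3)\ell/2})\sum_b|s_b|$. Since $(1+\sqrt3)/2>4/3$, the proof is complete.
\end{proof}

\begin{corollary}\label{tension}
There is a continuous map $\bk\mapsto(r_b)_{b\in E}$ on $\mathcal K$ such that
\[
\max_{b\in E}|r_b|\le2e^{-4\ell/3},\qquad W(\ba)=\sum_{b\in E}(\tau_b+r_b)s_b(\ba)\quad\text{for all }\ba .
\]
\end{corollary}

\begin{proof}
Let $\Sigma\subset\R^E$ be the range of the linear map $\ba\mapsto(s_b(\ba))_b$; it does not depend on $\bk$. By Proposition \ref{work}, $W-\sum_b\tau_bs_b$ defines a linear functional on $\Sigma$ whose norm, relative to $\sum_b|s_b|$, is at most $e^{-4\ell/3}$. Represent it through the Euclidean scalar product by a vector $z(\bk)\in\Sigma$, which is continuous in $\bk$.

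By the Hahn--Banach theorem, for each $\bk$ there is $n_{\bk}\in\Sigma^\perp$ with $|z(\bk)+n_{\bk}|_\infty\le e^{-4\ell/3}$. Then $|z(\bk')+n_{\bk}|_\infty<2e^{-4\ell/3}$ for all $\bk'$ near $\bk$. A partition of unity on the compact set $\mathcal K$ combines finitely many of the $n_{\bk}$ into a continuous map $n:\mathcal K\to\Sigma^\perp$ with $|z+n|_\infty\le2e^{-4\ell/3}$. Take $r=z+n$.
\end{proof}

\section{Existence of solutions}

We now choose the profiles, positions and strengths by a single fixed point argument. At the fixed point all the multipliers vanish, and $\psi$ is steady.

\subsection{Vanishing of the multipliers}

\begin{proposition}\label{fixed}
There is $\bk\in\mathcal K$ such that, for every $i\in I$ and some constant $\nu_i$,
\begin{equation}\label{autonomous}
\omega_i=q_i\eta^{-2}g\big(\psi/q_i-\nu_i\big)\qquad\text{in }B(p_i,2\eta).
\end{equation}
\end{proposition}

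\begin{proof}
\textbf{Step 1.} Let $H_b=D^2\Phi_b(m_b)$. Define a map $\bk\mapsto\hat{\bk}$ by
\[
\hat\rho_i=\rho[h_i],\qquad\hat p_b=p_b-H_b^{-1}\frac{F_b}{q_b},\qquad\hat q_b=-\frac{K'(\ell)+r_b}{t_b\cdot\nabla K(x_b^+-p_b)} .
\]
We check that it maps $\mathcal K$ into itself. By Corollary \ref{hsmall} and Proposition \ref{core}, $\hat\rho_i\in\mathcal P_\Lambda$.

The eigenvalues of $H_b$ are $2K''(\ell/2)$ and $4K'(\ell/2)/\ell$, so $|H_b^{-1}|\le C\ell/K(\ell/2)$ by \eqref{K}. Also $\nabla\Phi_b(m_b)=0$, and $|D^3\Phi_b|\le CK(\ell/2)$ on $B(m_b,1)$. Lemma \ref{midforce} and Taylor's formula give
\[
|\hat p_b-m_b|\le C\ell\Big(\ell^{-4}+\frac{e^{-5\ell/6}}{K(\ell/2)}\Big)\le\ell^{-2}.
\]
Finally, $t_b\cdot\nabla K(x_b^+-p_b)=K'(\ell/2)(1+O(\ell^{-2}))$ and $|r_b|\le2e^{-4\ell/3}$. By \eqref{K},
\[
\hat q_b=-2^{-1/2}e^{-\ell/2}\big(1+O(\ell^{-1})\big),
\]
which lies in the interval required in \eqref{conf}.

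The map is continuous, so Schauder's theorem provides a fixed point $\bk$. It satisfies
\begin{equation}\label{fp}
\rho_i=\rho[h_i]\quad(i\in I),\qquad F_b=0,\quad\tau_b+r_b=0\quad(b\in E).
\end{equation}

\textbf{Step 2.} Let $(v_i,\mu_i,\lambda_i)$ correspond to $h_i$ in Proposition \ref{core}. By \eqref{coreeq}, \eqref{hi} and \eqref{fp},
\[
v_i(y)=q_i^{-1}\psi(p_i+\eta y)-\nu_i,\qquad\nu_i:=\gamma_i+\mu_i .
\]
For a rigid field $R$, apply \eqref{mult} to the rigid field $y\mapsto R(p_i+\eta y)$. This gives
\[
\int\omega_i\,R\cdot\nabla\psi=-\frac{q_i^2}\eta\,\lambda_i\cdot R(p_i)\int_{B_2}g(v_i).
\]
Taking $R$ constant, we see that $F_i$ is a nonzero multiple of $\lambda_i$. For general $R$, the integral therefore equals $R(p_i)\cdot F_i$. Since $F_b=0$ for all $b\in E$, it follows that
\[
W(\ba)=\sum_{x\in X}a_x\cdot F_x .
\]
On the other hand, $W(\ba)=0$ for every $\ba$, by Corollary \ref{tension} and \eqref{fp}. Hence $F_x=0$ for all $x\in X$. So all the $\lambda_i$ vanish, and $\rho_i=g(v_i)$, which is \eqref{autonomous}.
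\end{proof}

\subsection{Proof of Theorem \ref{thm4} for finitely many squares}

None of the lower bounds imposed on $\ell$ depends on $D$. We now fix $\ell$ once and for all, so that $\eta$ and $L$ become absolute constants.

Let $\psi$ correspond to the configuration of Proposition \ref{fixed}. By (T1) and Proposition \ref{sub}(i), $|\psi|\le C$. By \eqref{main}, \eqref{autonomous} and Proposition \ref{sub}(ii),
\begin{alignat*}{2}
\Delta\psi&=\psi-q_i\eta^{-2}g(\psi/q_i-\nu_i)&\qquad&\text{in }B(p_i,2\eta),\\
\Delta\psi&=\psi&&\text{in }\{\dist(\cdot,N)<c\eta\}\setminus\textstyle\bigcup_i\overline{B(p_i,3\eta/2)},\\
\Delta\psi&=\eta f_\sigma(\psi/\eta),\quad\psi\ge c_\sigma\eta&&\text{in }U_\sigma .
\end{alignat*}
Every point of the plane is the center of a ball, of a fixed absolute radius, that lies in one of these sets. In the first two cases we apply Schauder estimates, recalling that $g$ and all its derivatives are bounded. In the third case we apply Lemma \ref{dead}(ii). It follows that $\psi$ is smooth, with bounds on each derivative that do not depend on $D$.

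Near each point, $\Delta\psi$ is a smooth function of $\psi$, except at the points of $U_\sigma$ where $\psi=c_\sigma\eta$. These points are local minima, so $\nabla\psi=0$ there. Hence \eqref{stream} holds everywhere.

Every vertex lies within distance $\ell$ of $\Gamma$. By Proposition \ref{sub}(iii), $\psi=\frac\eta4\one_D$ wherever $\dist(x,\Gamma)\ge10\ell=L/10$. Thus $4\eta^{-1}\psi(Lx)$ has all the properties required in Theorem \ref{thm4} for the set $L^{-1}D$. For the empty set we take $\Psi_\emptyset=0$. \qed

\section{Solutions with infinitely many bumps}

The bounds of Section 5 do not depend on the number of bumps, so we can pass to unbounded walls. We then stack walls along the level sets of a given function.

\begin{proof}[Proof of Theorem \ref{thm4}]
Let $D$ be any union of unit squares of the grid, and let $D^{(n)}$ be the union of those contained in $[-n,n]^2$. The functions $\Psi_{D^{(n)}}$ are bounded in every $C^k(\R^2)$. A subsequence converges in $C^\infty_{loc}$ to a steady function $\Psi_D$ that obeys the same bounds. On any bounded set, $D^{(n)}$ agrees with $D$ for large $n$. Hence $\Psi_D=\one_D$ wherever $\dist(x,\partial D)\ge\frac1{10}$.
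\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Replacing $\varphi$ by $\e^{-1}\varphi(\e\,\cdot)$, we may assume that $\e=1$. For each closed unit square $Q$ of the grid, with center $z_Q$, let
\[
n_Q=\big\lceil\tfrac12\varphi(z_Q)-\tfrac12\big\rceil .
\]
Then $|\varphi-2n_Q|\le2$ on $Q$. If $Q$ and $Q'$ meet, then $\frac12|\varphi(z_Q)-\varphi(z_{Q'})|<1$, so $|n_Q-n_{Q'}|\le1$. For $j\ge1$ put
\[
D_j=\bigcup_{n_Q\ge j}Q,\qquad D_{-j}=\bigcup_{n_Q\le-j}Q .
\]
On the squares that contain a given point of $\partial D_j$, the number $n_Q$ takes exactly the values $j-1$ and $j$. At a point of $\partial D_{-j}$ it takes exactly the values $-j$ and $-j+1$. So all these boundaries are pairwise disjoint. Being unions of closed grid edges, they are at mutual distance at least $1$. Define
\[
\psi=2\sum_{j\ge1}\big(\Psi_{D_j}-\Psi_{D_{-j}}\big).
\]
The sum is locally finite. Near any point, all terms but at most one are constant and equal to the corresponding indicator function. Therefore $\psi$ is steady, and $\|D^k\psi\|_\infty\le2A_k$ for $k\ge1$.

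In the interior of $Q$ we have $\sum_j(\one_{D_j}-\one_{D_{-j}})=n_Q$, so $|\psi-2n_Q|\le2(A_0+1)$. This gives $\|\psi-\varphi\|_\infty\le2A_0+4$.

Finally, suppose that $\varphi$ is constant on $B(x,2)$. Then $n_Q$ has the same value $n$ on all squares that meet $B(x,1)$, and $\psi=2n$ near $x$. If the constant is zero, then $n=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that $\|v\|_\infty=1$. Extended by zero, $v$ is divergence-free in $\R^2$. So $v=\nabla^\perp\varphi$, where $\varphi$ is $1$-Lipschitz and $\varphi(0)=0$.

We first find $1$-Lipschitz functions $\varphi_n\to\varphi$, converging locally uniformly, each of which is locally constant outside a compact subset of $\Omega$. If $\Omega=\R^2$, take
\[
\varphi_n=\max\big\{\min\{\varphi,(n-|x|)^+\},\,-(n-|x|)^+\big\}.
\]
If $\Omega$ is smooth and bounded, then $Z=\varphi(\R^2\setminus\Omega)$ is a finite set, and we take
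\[
\varphi_n(x)=\int_0^{\varphi(x)}\one_{\{\dist(s,Z)>1/n\}}\,ds .
\]

Apply Theorem \ref{thm1} to $\varphi_n$, with $\e_n\to0$ so small that the resulting field $u_n=\nabla^\perp\psi_n$ has compact support in $\Omega$. Then $\|u_n\|_\infty\le C_1$, and $\psi_n\to\varphi$ locally uniformly. Hence $u_n\to v$ in the sense of distributions, and therefore weakly-$*$ in $L^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Here constants depend on $\varphi$. The upper bound follows from Theorem \ref{thm1}, applied to a multiple of $\varphi$ with $\e=C/M$.

For the lower bound, put $v=\nabla^\perp\varphi$. Since $v\cdot\nabla v$ is not a gradient, there are $r>0$ and a divergence-free field $\zeta\in C_c^\infty(B_r;\R^2)$ with $\int v\otimes v:\nabla\zeta\ne0$. This integral depends continuously on $v\in L^2(B_r)$, and it vanishes for every solution of \eqref{euler}. Consequently, for every steady $\psi$, the difference $z=\psi-\varphi$ satisfies $\|\nabla z\|_{L^2(B_r)}\ge c>0$.

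Let $\chi\ge0$ be a smooth, compactly supported function equal to $1$ on $B_r$. If $\|\Delta\psi\|_\infty\le M$ and $\|z\|_\infty\le1$, then
\[
c^2\le\int\chi|\nabla z|^2=\int\Big(\frac12z^2\Delta\chi-\chi z\Delta z\Big)\le C\|z\|_\infty(1+M).
\]
Hence $\|z\|_\infty\ge c_\varphi/M$ for $M\ge1$. If $\|z\|_\infty>1$, the same bound holds trivially.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AMPW} W.~Ao, M.~Musso, F.~Pacard and J.~Wei, Solutions without any symmetry for semilinear elliptic problems, \emph{J. Funct. Anal.} 270 (2016), 884--956.
\bibitem{CLW} D.~Cao, Z.~Liu and J.~Wei, Regularization of point vortices pairs for the Euler equation in dimension two, \emph{Arch. Ration. Mech. Anal.} 212 (2014), 179--217.
\bibitem{CPS} G.~Cerami, D.~Passaseo and S.~Solimini, Infinitely many positive solutions to some scalar field equations with nonsymmetric coefficients, \emph{Comm. Pure Appl. Math.} 66 (2013), 372--413.
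\bibitem{CSv} A.~Choffrut and V.~\v Sver\'ak, Local structure of the set of steady-state solutions to the 2D incompressible Euler equations, \emph{Geom. Funct. Anal.} 22 (2012), 136--201.
\bibitem{CSz} A.~Choffrut and L.~Sz\'ekelyhidi Jr., Weak solutions to the stationary incompressible Euler equations, \emph{SIAM J. Math. Anal.} 46 (2014), 4060--4074.
\bibitem{CDG} P.~Constantin, T.~D.~Drivas and D.~Ginsberg, Flexibility and rigidity in steady fluid motion, \emph{Comm. Math. Phys.} 385 (2021), 521--563.
\bibitem{DS} S.~Daneri and L.~Sz\'ekelyhidi Jr., Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations, \emph{Arch. Ration. Mech. Anal.} 224 (2017), 471--514.
\bibitem{DM} R.~J.~DiPerna and A.~Majda, Reduced Hausdorff dimension and concentration-cancellation for two-dimensional incompressible flow, \emph{J. Amer. Math. Soc.} 1 (1988), 59--95.
\bibitem{EH} T.~M.~Elgindi and Y.~Huang, On the flexibility of 2D Euler steady states, arXiv:2604.12962.
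\bibitem{EF} A.~Enciso and A.~J.~Fern\'andez, A new approach to compactly supported stationary Euler flows, arXiv:2610.37251.
\bibitem{EFR} A.~Enciso, A.~J.~Fern\'andez and D.~Ruiz, Smooth nonradial stationary Euler flows on the plane with compact support, arXiv:2406.04414.
\bibitem{EFRS} A.~Enciso, A.~J.~Fern\'andez, D.~Ruiz and P.~Sicbaldi, A Schiffer-type problem for annuli with applications to stationary planar Euler flows, \emph{Duke Math. J.} 174 (2025).
\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.
\bibitem{GPS} J.~G\'omez-Serrano, J.~Park and J.~Shi, Existence of non-trivial non-concentrated compactly supported stationary solutions of the 2D Euler equation with finite energy, arXiv:2112.03821.
\bibitem{GPSY} J.~G\'omez-Serrano, J.~Park, J.~Shi and Y.~Yao, Symmetry in stationary and uniformly rotating solutions of active scalar equations, \emph{Duke Math. J.} 170 (2021), 2957--3038.
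\bibitem{HN} F.~Hamel and N.~Nadirashvili, A Liouville theorem for the Euler equations in the plane, \emph{Arch. Ration. Mech. Anal.} 233 (2019), 599--642.
\bibitem{MPW} M.~Musso, F.~Pacard and J.~Wei, Finite-energy sign-changing solutions with dihedral symmetry for the stationary nonlinear Schr\"odinger equation, \emph{J. Eur. Math. Soc.} 14 (2012), 1923--1953.
\bibitem{PSZ} P.~Pucci, J.~Serrin and H.~Zou, A strong maximum principle and a compact support principle for singular elliptic inequalities, \emph{J. Math. Pures Appl.} 78 (1999), 769--789.
\bibitem{Ruiz} D.~Ruiz, Symmetry results for compactly supported steady solutions of the 2D Euler equations, \emph{Arch. Ration. Mech. Anal.} 247 (2023), Paper No.~40.
\bibitem{SVS} D.~Smets and J.~Van Schaftingen, Desingularization of vortices for the Euler equation, \emph{Arch. Ration. Mech. Anal.} 198 (2010), 869--925.
\bibitem{ZZ} C.~Zhang and X.~Zhang, Multi-bump solutions for sublinear elliptic equations with nonsymmetric coefficients, arXiv:2512.24234.
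\end{thebibliography}

\end{document}
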